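\documentclass[hidelinks, 10pt]{amsart}

\usepackage[margin=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\depth}{depth}
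\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rk}{rk}

\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[pr]{Remark}
\newtheorem{example}[pr]{Example}
\newtheorem{definition}[pr]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Akizuki-Nakano vanishing without Frobenius splitting]{Akizuki-Nakano vanishing without Frobenius splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective variety of dimension $d$ in characteristic $p$, with a very ample divisor $H$. We prove Kodaira-Akizuki-Nakano vanishing for all line bundles $L$ such that $L-\frac d2(K_X+(d+1)H)$ is ample. For each group $H^j(X,\Omega^i_X\otimes L^{-1})$ with $i\geq 1$ and $i+j<d$ we find the optimal multiple of $K_X$, in every dimension and characteristic. The proof rests on a twisted splitting of the de Rham complex that every smooth projective variety has. The untwisted case gives Petrov's theorem on quasi-$F$-split varieties.
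\end{abstract}

\maketitle

\section{Introduction}

The Kodaira-Akizuki-Nakano theorem says that $H^j(X,\Omega_X^i\otimes L^{-1})=0$ for $i+j<\dim X$ when $L$ is an ample line bundle on a smooth projective variety $X$ of characteristic zero. Over an algebraically closed field $k$ of characteristic $p>0$, which we fix from now on, the statement is false \cite{raynaud}, even for very ample $L$ \cite{lauritzen-rao}. It does hold when the de Rham complex of $X$ decomposes. Deligne and Illusie \cite{deligne-illusie} obtained a decomposition for varieties of dimension at most $p$ that lift to $W_2(k)$, and Petrov \cite[Theorem 1.1]{petrov} obtained one for quasi-$F$-split varieties of any dimension. Ishizuka and Yoshikawa \cite[Theorem A]{ishizuka-yoshikawa} then showed that a decomposition exists exactly when $\cO_X\to F_*\Omega_X^\bullet$ splits in the derived category.

In this paper we drop all such hypotheses on $X$, and determine how much positivity of $L$ is needed in exchange. The answer involves the numbers
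\[
\kappa_{2m}=m,\qquad \kappa_{2m+1}=m+\frac1p\qquad (m\geq 0).
\]

\begin{thm}[Corollary \ref{bundles: akn}]\label{intro: main}
Let $X$ be a smooth projective variety of dimension $d$ over $k$, let $H$ be a very ample divisor, and put $A_H=K_X+(d+1)H$. If $i+j<d$ and $L$ is a line bundle such that $L-(1+\kappa_j)A_H$ is ample, then
\[
H^j(X,\Omega^i_X\otimes L^{-1})=0.
\]
If $L-\kappa_dA_H$ is ample, for instance if $L-\frac d2A_H$ is ample, then the full Kodaira-Akizuki-Nakano vanishing holds: $H^j(X,\Omega^i_X\otimes L)=0$ for all $i+j>d$.
\end{thm}

The multiple of $K_X$ cannot be lowered in any bidegree with $i\geq 1$, whatever multiple of $H$ one allows in return.

\begin{thm}[Corollary \ref{examples: optimal}]\label{intro: optimal}
Fix integers $i\geq 1$, $j\geq 0$, $d>i+j$, and rational numbers $c<1+\kappa_j$ and $b$. There exist a smooth projective variety $X$ of dimension $d$ over $k$, a very ample divisor $H$, and an ample line bundle $L$, such that $L-cK_X-bH$ is ample and $H^j(X,\Omega^i_X\otimes L^{-1})\neq 0$.
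\end{thm}

Taking $(i,j)=(1,d-2)$ shows that $\kappa_d$ is optimal as well, for $d\geq2$. We make no claim about the optimality of the multiple of $H$.

For $j=0$ Theorem \ref{intro: main} is elementary, because $\Omega_X^i$ embeds in a sum of copies of $\cO_X(A_H)$. Criteria for the vanishing of $H^1(X,L^{-1})$ that need no lifting or splitting come from inseparable covers and bend-and-break \cite[II.6]{kollar}; see \cite{dicerbo-fanelli}, \cite{ye-zhu} for surfaces and \cite{kawakami-tanaka} for threefolds. Our subject is the groups with $i,j>0$, for which we know of no earlier bound of this strength. Extensions of Petrov's theorem to logarithmic pairs \cite{ishizuka-yoshikawa} and to singular threefolds \cite{kawakami} keep a splitting hypothesis.

The link with Petrov's theorem is the following notion. For a nef $\bQ$-divisor $A$, an {\it $A$-splitting} of $X$ is a map $F_*\Omega_X^\bullet\to\cE$ in the derived category, where $\cE=[\cE^0\to\cE^1]$ consists of sums of line bundles $\cO_X(M)$ with $A-M$ nef, such that $0\to\cO_X\to\cE^0\to\cE^1$ is exact on every fiber.

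\begin{thm}[Proposition \ref{split: variety}, Corollary \ref{dec: lift}, Theorem \ref{dec: vanishing}]\label{intro: splitting}
Let $X$ be a smooth projective variety of dimension $d$ over $k$.
\begin{enumerate}
\item $X$ has an $A_H$-splitting for every very ample divisor $H$.
\item Given an $A$-splitting, the de Rham complex decomposes up to $\cE$: for every $i$ the natural map $\Omega^i_X[-i]\to\Omega^i_X[-i]\otimes\cE$ lifts to $(\tau^{\leq i}F_*\Omega^\bullet_X)\otimes\cE$.
\item Given an $A$-splitting, $H^j(X,\Omega_X^i\otimes L^{-1})=0$ whenever $n=i+j<d$ and $L-(\lceil\frac n2\rceil+\frac1{p-1})A$ is ample.
\end{enumerate}
\end{thm}

A quasi-$F$-split variety has a $0$-splitting with $\cE=\cO_X$. For such splittings (2) and (3) are the decomposition and vanishing theorems of Petrov and Ishizuka-Yoshikawa. Hodge-to-de Rham degeneration follows from (2) in that case, but it fails for general $X$.

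The bound in (3) depends on the total degree $n$. To reach the optimal bound in each bidegree, we deduce Theorem \ref{intro: main} from the following version of the Le Potier-Sommese vanishing theorem \cite[Theorem 7.3.5]{lazarsfeld}. For an earlier approach to Le Potier's theorem through Frobenius, see \cite{arapura}.

\begin{thm}\label{intro: le potier}
Let $X$, $d$, $H$ be as in Theorem \ref{intro: main}. Let $Q$ be a globally generated vector bundle on $X$, and let $D$ be a divisor such that $D-A_H$ and $D-\det Q$ are nef. If $i+j<d$ and $L-\det Q-\kappa_jD$ is ample, then $H^j(X,\Lambda^iQ\otimes L^{-1})=0$.
\end{thm}

The proof expresses this group as the cohomology of a complex of anti-ample line bundles on a projective bundle $Y\to X$, and shows that Frobenius is injective on it. Two points give the exact constant. First, the positivity we need depends only on the distance between the cohomological degree and the lowest cohomology sheaf of the complex, which is why $i$ does not appear. Second, we treat the Frobenius of $X$ and the relative Frobenius of $Y\to X$ separately, each with its own splitting. Thus $D$ has to dominate $A_H$ and $\det Q$ individually, and not their sum.

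Section \ref{prelim} introduces the complexes we work with. In Section \ref{split} we construct the two splittings. Section \ref{dec} completes the proof of Theorem \ref{intro: splitting}, and Section \ref{bundles} proves Theorems \ref{intro: le potier} and \ref{intro: main}. The examples for Theorem \ref{intro: optimal} are in Section \ref{examples}.

\section{Preliminaries}\label{prelim}

Varieties are connected and defined over $k$. The vanishing statements over other fields of characteristic $p$ follow by extension of scalars. We write line bundles additively in statements about positivity, and denote the derived category of quasi-coherent sheaves on $X$ by $D(X)$.

\subsection{De Rham complex.} Let $F$ denote the absolute Frobenius. For a smooth variety $X$ of dimension $d$ put $\dR_X=F_*\Omega_X^\bullet$. This is a complex of vector bundles, and the Cartier isomorphism identifies $\cH^i(\dR_X)$ with $\Omega^i_X$ \cite[Theorem 7.2]{katz}. In top degree we get the Cartier operator $C:F_*\omega_X\to\omega_X$. Given \'etale coordinates $t_1,\ldots,t_d$ and a tuple $a$ of positive integers, write $|a|=\sum a_l$ and
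\[
t^a\dlog t=t_1^{a_1-1}\cdots t_d^{a_d-1}dt_1\wedge\ldots\wedge dt_d.
\]
If $p$ divides every $a_l$, then $C(t^a\dlog t)=t^{a/p}\dlog t$. If some $a_l$ is prime to $p$, then the form is exact, and hence killed by $C$:
\begin{equation}\label{prelim: exact}
t^a\dlog t=\pm\, a_l^{-1}\,d\Big(t^a\bigwedge_{m\neq l}\frac{dt_m}{t_m}\Big).
\end{equation}
The same formulas describe the relative Cartier operator of a smooth morphism.

\subsection{Complexes of line bundles.} Let $Z$ be a smooth projective variety.

\begin{definition}
Let $P$ be a bounded complex on $Z$, placed in degrees $\geq0$, whose terms are finite direct sums of line bundles. Let $t\geq 0$, and assume that $H^n(P\otimes k(z))=0$ for all $n<t$ and all closed points $z$. Let $B$ be a $\bQ$-divisor.
\begin{enumerate}
\item We say that $P$ has {\it type} $(B,t)$ if $B-M$ is nef for each summand $\cO(M)$ of each term.
\item We write $P\in\cC_Z(B,t)$ if $M-B$ is ample for each summand $\cO(-M)$ of each term.
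\end{enumerate}
\end{definition}

\begin{lm}\label{prelim: basic}
Let $P\in\cC_Z(B,t)$.
\begin{enumerate}
\item $H^n(Z,V\otimes P)=0$ for $n<t$ and every vector bundle $V$.
\item If $\cK$ has type $(B',t')$, then $P\otimes\cK\in\cC_Z(B-B',t+t')$. If $B-B'$ is nef, then $P\in\cC_Z(B',t)$. If $g:Z'\to Z$ is finite, then $g^*P\in\cC_{Z'}(g^*B,t)$.
\item If $B$ is nef and $n<\dim Z$, then $H^n(Z,F^{e*}P)=0$ for $e\gg0$.
\end{enumerate}
\end{lm}

\begin{proof}
If the lowest term of $P$ is in a degree $<t$, then the differential embeds it as a subbundle of the next term, and we may pass to the quotient. Repeating this, we replace $P$ by a complex of vector bundles in degrees $\geq t$, which gives (1). Part (2) follows from the definitions and the K\"unneth formula on fibers. In (3) all summands of $P$ are anti-ample. By Serre vanishing and duality, their high powers have no cohomology below degree $\dim Z$.
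\end{proof}

The next lemma lets us tensor with a globally generated bundle, at the cost of one copy of its determinant for each cohomological degree.

\begin{lm}\label{prelim: adjugate}
Let $Q$ be a globally generated vector bundle on $Z$, and let $D$ be a divisor with $D-\det Q$ nef. Suppose that for every $m\geq0$ the functor $H^n(Z,-)$ vanishes on $\cC_Z(B-(m+1)D,\,t+m)$. Then $H^n(Z,Q\otimes P)=0$ for all $P\in\cC_Z(B,t)$.
\end{lm}

\begin{proof}
Choose maps $\mu_1,\ldots,\mu_N:\cO_Z^{\rk Q}\to Q$ whose determinants have no common zero. The complex $\cJ=[\cO_Z\to(\det Q)^{\oplus N}]$ in degrees $0,1$ given by these determinants has type $(D,1)$. Put $P_m=P\otimes\cJ^{\otimes m}$, and consider the exact sequence
\[
H^n(Q\otimes P_{m+1})\to H^n(Q\otimes P_m)\to H^n(Q\otimes \det Q\otimes P_m)^{\oplus N}.
\]
The adjugate of $\mu_l$ factors multiplication by $\det\mu_l$ as $Q\to(\det Q)^{\oplus\rk Q}\to Q\otimes\det Q$. So the second arrow factors through copies of $H^n(\det Q\otimes P_m)$, which is zero by assumption. Thus the first arrow is surjective for all $m$. Finally, $H^n(Q\otimes P_m)=0$ for $m>n-t$ by Lemma \ref{prelim: basic}(1).
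\end{proof}

\subsection{\texorpdfstring{$A$}{A}-splittings.} We restate the definition from the introduction in this language.

\begin{definition}
Let $X$ be a smooth projective variety and $A$ a nef $\bQ$-divisor. An {\it $A$-splitting} of $X$ is a complex $\cE=[\cE^0\to\cE^1]$ in degrees $0,1$ together with a map $\rho:\dR_X\to\cE$ in $D(X)$, such that the complex
\[
\cI=[\cO_X\xrightarrow{\cH^0(\rho)}\cE^0\to\cE^1]
\]
in degrees $0,1,2$ has type $(A,2)$.
\end{definition}

We write $u:\cO_X\to\cE$ for the composition of $\rho$ with the unit $\cO_X\to\dR_X$. There is a distinguished triangle $\cI\to\cO_X\xrightarrow{u}\cE$.

\begin{example}
A retraction of $\cO_X\to\dR_X$ is a $0$-splitting with $\cE=\cO_X$. These retractions are the Hodge-Tate splittings of \cite{ishizuka-yoshikawa}. A quasi-$F$-splitting is a retraction of $\cO_X\to F_*W_n(\cO_X)/p$. That map factors through $\dR_X$ by \cite[Corollary 4.4]{petrov}, so quasi-$F$-split varieties have $0$-splittings.

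There are intermediate cases too. If $X_1$ is quasi-$F$-split and $X_2$ has an $A$-splitting, then the K\"unneth formula gives a $\mathrm{pr}_2^*A$-splitting of $X_1\times X_2$.
\end{example}

\section{Construction of splittings}\label{split}

\subsection{Projective varieties.} Let $X$ be smooth and projective of dimension $d\geq1$, and let $\cO_X(1)=\cO_X(H)$ be very ample. The bundle of first jets
\begin{equation}\label{split: jets}
0\to\Omega^1_X(1)\to J^1(H)\to\cO_X(1)\to0
\end{equation}
is globally generated and has determinant $A_H$. In particular, $A_H$ is nef.

Choose $q=p^e$ with $e\geq1$ so large that $H^{>0}(X,\omega_X(mq))=0$ for all $m\geq1$, and put $\cG=F^e_*\omega_X$. Then $\cG(m)$ has no higher cohomology for $m\geq1$. Using the regularity of such sheaves in place of Kodaira vanishing is an idea of Keeler \cite{keeler}. We need to control relations as well as generators, and we do so by a Koszul cohomology computation as in \cite{green}.

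\begin{lm}\label{split: presentation}
There is an exact sequence $\cF'_1\to\cF_0\to\cG\to0$ on $X$ in which $\cF_0$ and $\cF_1'$ are finite sums of line bundles $\cO_X(-m)$ with $m\leq d+1$.
\end{lm}

\begin{proof}
Put $U=H^0(X,\cO_X(1))$, $S=\Sym U$ and $\Gamma=\bigoplus_{m\geq1}H^0(X,\cG(m))$. Let $c$ be the codimension of $X$ in $\Proj S$. The kernel $\cM$ of $U\otimes\cO_X\to\cO_X(1)$ has rank $c+d$ and determinant $\cO_X(-1)$, and there are exact sequences
\begin{equation}\label{split: koszul}
0\to\Lambda^{a+1}\cM\to\Lambda^{a+1}U\otimes\cO_X\to(\Lambda^a\cM)(1)\to0.
\end{equation}
Let $w\geq d+1$. By the Koszul resolution of $k$, the group $T_{i,w}=\Tor_i^S(\Gamma,k)_{i+w}$ is the cokernel of $\Lambda^{i+1}U\otimes\Gamma_{w-1}\to H^0(\Lambda^i\cM\otimes\cG(w))$. Since $\cG(w-1),\ldots,\cG(w-d)$ have no higher cohomology, the sequences (\ref{split: koszul}) give
\[
T_{i,w}\simeq H^1(\Lambda^{i+1}\cM\otimes\cG(w-1))\simeq\ldots\simeq H^d(\Lambda^{i+d}\cM\otimes\cG(w-d)).
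\]
By the projection formula and Serre duality,
\[
\dim T_{i,w}=\dim H^0\big(X,F^{e*}((\Lambda^{c-i}\cM)(d+1-w))\big).
\]
This is zero for $w>d+1$, since $\Lambda^{c-i}\cM$ embeds in a trivial bundle. Now let $w=d+1$. We have $H^0(F^{e*}\cM)=0$, because the $q$-th powers of a basis of $U$ are linearly independent. For $a\geq1$ the bundle $\Lambda^a\cM$ embeds in $\cM\otimes U^{\otimes(a-1)}$. So $T_{i,d+1}$ is zero unless $i=c$, in which case it has dimension one.

Let $\Phi_1\xrightarrow{\delta}\Phi_0\to\Gamma\to0$ be a minimal graded free presentation. We have shown that all generators of $\Phi_0$ and $\Phi_1$ have degree $\leq d+1$, except for one generator $r\in\Phi_1$ of degree $d+2$ when $c=1$. For $c\neq1$ we finish by sheafifying and restricting to $X$.

For $c=1$ we show that $r$ becomes redundant on $X$. Let $f$ be the equation of $X$, of degree $n$, and write $\Phi_1=\Phi_1'\oplus Sr$. Lift the composition $\Phi_0\to\Gamma\xrightarrow{C^e}(S/f)(n-d-2)$ to a map $\mu:\Phi_0\to S(n-d-2)$. Then $\mu\delta=f\lambda$ for a map $\lambda:\Phi_1\to S(-d-2)$, which vanishes on $\Phi_1'$ for degree reasons. Let $x\in X$. Since $C^e:\cG\to\omega_X$ is surjective, there is a homogeneous $v\in\Phi_0$ with $\mu(v)(x)\neq0$. As $f$ kills $\Gamma$, we can write $fv=\delta(v'+hr)$ with $v'\in\Phi_1'$. Applying $\mu$ gives $\mu(v)=h\lambda(r)$, so $h(x)\neq0$. On $X$ we have $h\delta(r)=-\delta(v')$. Hence $\Phi_1'$ and $\Phi_1$ have the same image on $X$ near $x$.
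\end{proof}

\begin{pr}\label{split: variety}
The variety $X$ has an $A_H$-splitting $\cE_X$ that is induced by a map of complexes $[F_*\cO_X\xrightarrow{d}F_*\Omega^1_X]\to\cE_X$.
\end{pr}

\begin{proof}
Let $g_0$ be the composition $\cF_0\to\cG\xrightarrow{C^{e-1}}F_*\omega_X$. We will find a finite sum $\cF_1$ of line bundles $\cO_X(-m)$ with $m\leq d+1$, and maps $\delta:\cF_1\to\cF_0$ and $g_1:\cF_1\to F_*\Omega_X^{d-1}$, such that
\begin{equation}\label{split: data}
d\circ g_1=g_0\circ\delta\qquad\text{and}\qquad\cF_1\xrightarrow{\delta}\cF_0\xrightarrow{C g_0}\omega_X\to0\ \text{ is exact.}
\end{equation}

Given $x\in X$, choose $x_0,\ldots,x_d\in U$ such that $x_0(x)\neq0$ and the functions $t_l=x_l/x_0$ are \'etale coordinates at $x$. Near $x$, the kernel of $C^e:\cG\to\omega_X$ has as a basis the forms $t^a\dlog t$ with $1\leq a_l\leq q$ and $a\neq(q,\ldots,q)$. A wedge product of $m$ of the $dt_l$ becomes regular on $X$ after multiplication by $x_0^{m+1}$. So $t^a\dlog t$ becomes regular after multiplication by $x_0^{|a|+1}$. Since $|a|+1\leq qd$, we obtain global sections
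\[
s_a=x_0^{qd}\,t^a\dlog t\in H^0(X,\cG(d))=\Gamma_d.
\]
The section $C^{e-1}(s_a)$ is either zero or equal to $x_0^{pd}t^{b}\dlog t$, where $b=a/p^{e-1}$. In the second case $1\leq b_l\leq p$ for all $l$, and some $b_l$ is less than $p$. The primitive of $t^b\dlog t$ in (\ref{prelim: exact}) becomes regular after multiplication by $x_0^{|b|+1}$, and $|b|+1\leq pd$. So in both cases $C^{e-1}(s_a)=d\eta_a$ for a global section $\eta_a$ of $(F_*\Omega^{d-1}_X)(d)$.

Finitely many such charts cover $X$. Let $\cF_1$ be the sum of $\cF_1'$ and one copy of $\cO_X(-d)$ for each resulting section $s_a$. On $\cF_1'$, let $\delta$ be the map of Lemma \ref{split: presentation} and let $g_1=0$. On the copy indexed by $s_a$, let $\delta$ be given by a lift of $s_a$ to $\Phi_0$, and let $g_1$ be given by $\eta_a$. Then (\ref{split: data}) holds.

Now put $\cE_X^m=\cHom(\cF_m,\omega_X)$ for $m=0,1$, with differential dual to $\delta$. Define $\rho^0:F_*\cO_X\to\cE^0_X$ and $\rho^1:F_*\Omega^1_X\to\cE^1_X$ by
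\begin{equation}\label{split: rho}
\rho^0(f)(v)=C(f\,g_0(v)),\qquad \rho^1(\alpha)(v)=-C(\alpha\wedge g_1(v)).
\end{equation}
This is a map of complexes, because $C$ kills $d(f\,g_1(v))=df\wedge g_1(v)+f\,g_0(\delta v)$. The sequence $0\to\cO_X\to\cE_X^0\to\cE_X^1$ is dual to the right exact sequence in (\ref{split: data}), so it is exact on every fiber. The summands of $\cE_X$ are $\omega_X(m)$ with $m\leq d+1$, as required.
\end{proof}

\subsection{Projective bundles.}\label{split: bundles} Let $E$ be a globally generated vector bundle of rank $s\geq1$ on $X$. Put $Y=\bP(E)=\Proj\Sym E$ and $Y'=\bP(F^*E)$, with projections $\pi$ and $\pi'$ to $X$. The absolute Frobenius of $Y$ factors as
\[
Y\xrightarrow{\ \phi\ }Y'\xrightarrow{\ \beta\ }Y,
\]
where $\phi$ is the relative Frobenius over $X$, and $\beta$ is the base change of the Frobenius of $X$.

\begin{pr}\label{split: relative}
There is a complex $\cI_E=[\cO_X\to\cE^0_E\to\cE^1_E]$ of type $(p\det E,2)$ on $X$ such that the map $\cO_{Y'}\to\pi'^*\cE_E$ extends to a map of complexes
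\[
[\phi_*\cO_Y\xrightarrow{d}\phi_*\Omega^1_{Y/X}]\to\pi'^*\cE_E.
\]
\end{pr}

\begin{proof}
Grade the relative differential forms of the $\cO_X$-algebra $S=\Sym E$ by giving both $x$ and $dx$ weight $1$, for $x\in E$. Let $\Theta^m$ be the weight $ps$ part of $\Omega^m_{S/\cO_X}$. Then $\Theta^s=\det E\otimes\Sym^{(p-1)s}E$, and the relative Cartier operator restricts to a surjection $C:\Theta^s\to(\det E)^p$.

Choose a surjection $V\otimes\cO_X\to E$ from a trivial bundle, with kernel $\cK$. Put $\cF_0=\det E\otimes\Sym^{(p-1)s}V$, and let $g_0:\cF_0\to\Theta^s$ be the natural surjection. We claim that the kernel of $Cg_0$ is generated by global sections $v$ such that $g_0(v)\in dH^0(X,\Theta^{s-1})$.

First, the kernel of $g_0$ is globally generated. Indeed, it is a quotient of a sum of copies of $\cK\otimes\det E$, which is a quotient of $\Lambda^{s+1}V\otimes\cO_X$. Second, let $x_1,\ldots,x_s\in V$ give a basis of $E$ on an open set. On this set, the kernel of $C$ is spanned by the forms $x^a\dlog x$ with $a_l\geq1$, $|a|=ps$ and $a\neq(p,\ldots,p)$. Each of them is the image of the global section $(x_1\wedge\ldots\wedge x_s)\otimes\prod x_l^{a_l-1}$ of $\cF_0$. Some $a_l$ is prime to $p$, so (\ref{prelim: exact}) provides a global primitive. This proves the claim.

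We therefore have a trivial bundle $\cF_1$, with maps $\delta:\cF_1\to\cF_0$ and $g_1:\cF_1\to\Theta^{s-1}$, such that $dg_1=g_0\delta$ and $\cF_1\to\cF_0\to(\det E)^p\to0$ is exact. Put $\cE_E^m=\cHom(\cF_m,(\det E)^p)$. These are sums of copies of $(\det E)^{p-1}$ and $(\det E)^p$, so $\cI_E$ has type $(p\det E,2)$.

Local sections of $\cO_Y$ and $\Omega^1_{Y/X}$ are functions and one-forms of weight zero on homogeneous localizations of $S$. On these localizations $C$ is linear over $\cO_{Y'}$, and takes $s$-forms of weight $ps$ to sections of $\pi'^*(\det E)^p$. Hence the formulas (\ref{split: rho}) define the required map.
\end{proof}

\section{Varieties with an \texorpdfstring{$A$}{A}-splitting}\label{dec}

In this section we prove parts (2) and (3) of Theorem \ref{intro: splitting}. The starting point is the decomposition of $F^*\dR_X$ due to Bhatt and Vologodsky, which also underlies \cite{petrov}. We need it to be compatible with connections, so we include a proof. It uses a double complex built from a connection and its $p$-curvature, in the manner of Ogus \cite{ogus}.

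\begin{pr}\label{dec: universal}
For a smooth variety $X$ and every $i$, the projection $(\tau^{\leq i}\dR_X)\otimes\dR_X\to\Omega^i_X[-i]\otimes\dR_X$ has a section in $D(X)$.
\end{pr}

\begin{proof}
Let $\cD$ be the divided power envelope of the diagonal in $X\times X$. It has two $\cO_X$-module structures, with commuting integrable connections $\nabla_1$ and $\nabla_2$. The two structures agree on $p$-th powers. For \'etale coordinates $t_l$, put $\xi_l=t_l\otimes1-1\otimes t_l$. For the second structure, $\cD$ is the divided power polynomial algebra over $\cO_X$ in the $\xi_l$. The connection $\nabla_1$ and its $p$-curvature $\psi:\cD\to\cD\otimes_{\cO_X,F}\Omega^1_X$ are given by
\[
\nabla_1(g)=\sum_l dt_l\otimes\partial_{\xi_l}g,\qquad\psi(g)=\sum_l\partial_{\xi_l}^pg\otimes dt_l.
\]
They define a double complex with terms $\Omega^a_X\otimes_{\cO_X}\cD\otimes_{\cO_X,F}\Omega^b_X$, where the first tensor product uses the first module structure. The second structure and $\nabla_2$ make it a double complex of modules with integrable connection.

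In one variable, $\partial_\xi$ and $\partial_\xi^p$ are surjective. Their kernels are spanned by $1$ and by $1,\xi,\ldots,\xi^{p-1}$, respectively. Taking tensor products, we see that for fixed $b$ the $\nabla_1$-complex resolves $F^*\Omega^b_X$, and for fixed $a$ the $\psi$-complex resolves $\Omega^a_X\otimes_{\cO_X^p}\cO_X=F^*F_*\Omega_X^a$. In both cases $\nabla_2$ restricts to the canonical connection of the Frobenius pullback. Hence
\[
F^*\dR_X\simeq\bigoplus_bF^*\Omega^b_X[-b]
\]
in the derived category of modules with integrable connection. In particular, the projection $F^*\tau^{\leq i}\dR_X\to F^*\Omega^i_X[-i]$ has a section in that category. Now apply the exact functor $(N,\nabla)\mapsto F_*(N\otimes\Omega_X^\bullet)$. By the projection formula it takes $F^*K$ to $K\otimes\dR_X$, naturally in the complex $K$.
\end{proof}

\begin{cor}\label{dec: lift}
Let $\rho:\dR_X\to\cE$ be any map in $D(X)$, and let $u:\cO_X\to\cE$ be its composition with the unit. Then $\id\otimes u:\Omega^i_X[-i]\to\Omega^i_X[-i]\otimes\cE$ lifts to $(\tau^{\leq i}\dR_X)\otimes\cE$.
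\end{cor}

\begin{proof}
Compose the unit $\Omega^i_X[-i]\to\Omega_X^i[-i]\otimes\dR_X$, the section of Proposition \ref{dec: universal}, and $\id\otimes\rho$.
\end{proof}

When $u$ is the identity of $\cO_X$, the sum of these lifts is a quasi-isomorphism $\bigoplus\Omega^i_X[-i]\to\dR_X$. In general the lifts lose information, and $\cI$ measures the loss. We keep track of it in the Deligne-Illusie-Raynaud induction \cite[Lemme 2.9]{deligne-illusie}. For a complex $P$ put
\[
\Hdg^n(P)=\bigoplus_iH^{n-i}(X,\Omega^i_X\otimes P).
\]
Theorem \ref{intro: splitting}(3) is the case $P=L^{-1}$, $t=0$ of the following.

\begin{thm}\label{dec: vanishing}
Let $X$ be a smooth projective variety of dimension $d$ with an $A$-splitting. For $r\geq0$ put $c_r=\lceil\frac r2\rceil+\frac1{p-1}$. If $P\in\cC_X(c_rA,t)$ and $n=t+r<d$, then $\Hdg^n(P)=0$.
\end{thm}

\begin{proof}
We use induction on $r$. For $r=0$, Lemma \ref{prelim: basic}(1) shows that $\Hdg^t(P)=H^t(P)$ and that $H^{t-1}(P\otimes (F^e_*\cO_X/\cO_X))=0$. So $H^t(P)$ embeds in $H^t(F^{e*}P)$, which is zero for $e\gg0$.

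Let $r\geq1$. The given complex lies in $\cC_X(c_rA+\Delta,t)$ for a small ample $\bQ$-divisor $\Delta$. We show by descending induction on $e$ that $\Hdg^n$ vanishes on the whole class
\[
\cC_e=\cC_X(c_rA+p^e\Delta,t).
\]
Fujita's theorem \cite{fujita} gives an ample divisor $H_0$ such that $H^{>0}(X,\Omega^i_X(M))=0$ for all $i$ whenever $M-H_0$ is nef. By Serre duality, our assertion holds once $p^e\Delta-H_0$ is ample.

Assume it for $\cC_{e+1}$, and let $P\in\cC_e$. By induction on $r$ we have $\Hdg^{n-1}(P)=0$. We also have $\Hdg^n(P\otimes\cI)=0$. Indeed, $P\otimes\cI\in\cC_X((c_r-1)A,t+2)$, so this follows from Lemma \ref{prelim: basic}(1) if $r=1$, and from the equality $c_r-1=c_{r-2}$ and induction if $r\geq2$. The triangle $\cI\to\cO_X\to\cE$ now shows that
\begin{equation}\label{dec: two facts}
\Hdg^{n-1}(P\otimes\cE)=0,\qquad \Hdg^n(P)\hookrightarrow\Hdg^n(P\otimes\cE).
\end{equation}

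Since $c_r\geq\frac p{p-1}$, we have $p(c_r-1)\geq c_r$, so $F^*(P\otimes\cE)\in\cC_{e+1}$. The Hodge filtration and the projection formula then give $H^n(\dR_X\otimes P\otimes\cE)=0$. The first part of (\ref{dec: two facts}) gives $H^{n-1}(\tau^{>i}\dR_X\otimes P\otimes\cE)=0$. Together these imply
\[
H^n(\tau^{\leq i}\dR_X\otimes P\otimes\cE)=0\qquad\text{for all }i.
\]
By Corollary \ref{dec: lift}, the injection in (\ref{dec: two facts}) factors through the sum of these groups. Hence $\Hdg^n(P)=0$.
\end{proof}

\section{Vanishing on projective bundles}\label{bundles}

We now prove Theorems \ref{intro: le potier} and \ref{intro: main}. The splittings of Section \ref{split} enter through the following criterion.

\begin{lm}\label{bundles: criterion}
Let $g:Z'\to Z$ be a finite flat map of smooth projective varieties. Let $\Omega$ be a vector bundle on $Z'$, and let $\cK=[g_*\cO_{Z'}\to g_*\Omega]$ be an $\cO_Z$-linear complex in degrees $0,1$ whose differential kills $\cO_Z$. Let $\cK\to\cE$ be a map of complexes, and let $\cI$ be the fiber of $\cO_Z\to\cE$. If a bounded complex of vector bundles $P$ satisfies
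\[
H^n(Z,P\otimes\cI)=0\qquad\text{and}\qquad H^{n-1}(Z',\Omega\otimes g^*P)=0,
\]
then $g^*:H^n(Z,P)\to H^n(Z',g^*P)$ is injective.
\end{lm}

\begin{proof}
The map factors as $H^n(P)\to H^n(P\otimes\cK)\to H^n(g^*P)$. The first arrow is injective, because its composition with the map to $H^n(P\otimes\cE)$ is. The kernel of the second arrow is a quotient of $H^{n-1}(\Omega\otimes g^*P)$.
\end{proof}

For the rest of the section, $X$ and $H$ are as in Theorem \ref{intro: main}. We use the same letter for a divisor on $X$ and for its pullback to a projective bundle. The properties of the numbers $\kappa_r$ that we need are
\begin{equation}\label{bundles: kappa}
\kappa_r-\kappa_{r-2}=1,\qquad \kappa_r-\kappa_{r-1}\geq\frac1p.
\end{equation}

\begin{pr}\label{bundles: main}
Let $E$ be a non-zero globally generated vector bundle on $X$, let $Y=\bP(E)$, and let $D$ be a divisor on $X$ such that $D-A_H$ and $D-\det E$ are nef. If $r\geq0$, $P\in\cC_Y(\kappa_rD,t)$ and $n=t+r<\dim Y$, then $H^n(Y,P)=0$.
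\end{pr}

\begin{proof}
We use induction on $r$, for all $E$, $D$ and $t$ at once. Whenever the argument calls for a negative value of $r$, the required vanishing is Lemma \ref{prelim: basic}(1). Keep the notation of \S\ref{split: bundles}. The divisor $D$ is nef, and the pairs $(E,pD)$ and $(F^*E,pD)$ also satisfy the hypotheses of the proposition.

{\it Step 1.} Let $(Z,\Omega)$ be either $(Y',\pi'^*\Omega^1_X)$ or $(Y,\Omega^1_{Y/X})$. We claim that
\begin{equation}\label{bundles: one forms}
H^{n-1}(Z,\Omega\otimes P')=0\qquad\text{for all }P'\in\cC_Z(p\kappa_rD,t).
\end{equation}
In both cases there is an exact sequence
\[
0\to\Omega\to Q(-N)\to\cO_Z\to0
\]
with $Q$ globally generated, $D-\det Q$ nef, and $N$ nef. In the first case it comes from (\ref{split: jets}), and in the second it is the Euler sequence, with $Q=\pi^*E$. By induction $H^{n-2}(P')=0$, so it suffices to show that $H^{n-1}(Q\otimes P'(-N))=0$. For $0\leq m\leq r-1$, the inequality in (\ref{bundles: kappa}) gives
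\[
\cC_Z\big(p\kappa_rD-(m+1)D,\,t+m\big)\subset\cC_Z\big(\kappa_{r-1-m}\,pD,\,t+m\big).
\]
By induction, applied with the divisor $pD$, the functor $H^{n-1}$ vanishes on the right-hand class. For $m\geq r$ it vanishes on the left-hand class because $n-1<t+m$. Lemma \ref{prelim: adjugate} now proves the claim.

{\it Step 2.} The map $\beta^*:H^n(Y,P)\to H^n(Y',\beta^*P)$ is injective. By base change,
\[
\pi^*[F_*\cO_X\to F_*\Omega^1_X]=[\beta_*\cO_{Y'}\to\beta_*\pi'^*\Omega^1_X].
\]
So we can apply Lemma \ref{bundles: criterion} to the pullback of the map in Proposition \ref{split: variety}. Here $\cI$ has type $(D,2)$. Thus $P\otimes\cI\in\cC_Y((\kappa_r-1)D,t+2)$, and $H^n(P\otimes\cI)=0$ by (\ref{bundles: kappa}) and induction. The other hypothesis of the lemma is (\ref{bundles: one forms}) for $\beta^*P\in\cC_{Y'}(p\kappa_rD,t)$.

{\it Step 3.} The map $\phi^*:H^n(Y',\beta^*P)\to H^n(Y,F^*P)$ is injective. We apply Lemma \ref{bundles: criterion} to the map in Proposition \ref{split: relative}. Here $\cI=\pi'^*\cI_E$ has type $(pD,2)$. Thus $\beta^*P\otimes\cI\in\cC_{Y'}((\kappa_r-1)pD,t+2)$, and its $H^n$ vanishes by induction, applied to $(F^*E,pD)$. The other hypothesis is (\ref{bundles: one forms}) for $F^*P\in\cC_Y(p\kappa_rD,t)$.

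By Steps 2 and 3, $H^n(Y,P)$ embeds in $H^n(Y,F^*P)$. The complex $F^*P$ again lies in $\cC_Y(\kappa_rD,t)$, so we may iterate, and we conclude by Lemma \ref{prelim: basic}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro: le potier}]
We may assume that $a=\rk Q-i$ is non-negative. Put $M=L\otimes(\det Q)^{-1}$, so that $\Lambda^iQ\otimes L^{-1}=\Lambda^aQ^\vee\otimes M^{-1}$ and $M-\kappa_jD$ is ample. Since $Q$ is globally generated, there is an exact sequence of vector bundles
\[
0\to Q^\vee\to V\otimes\cO_X\to E\to0
\]
with $s=\rk E\geq1$. The bundle $E$ is globally generated, $\det E=\det Q$, and $\dim V=a+i+s$.

On $Y=\bP(E)$, let $\cM$ be the kernel of $V\otimes\cO_Y\to\cO_Y(1)$. It contains $\pi^*Q^\vee$, with quotient $\Omega^1_{Y/X}(1)$. Since $R\pi_*(\Omega^b_{Y/X}(b))=0$ for all $b\geq1$, we get $R\pi_*\Lambda^a\cM=\Lambda^aQ^\vee$. On the other hand, the Koszul complex gives a resolution
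\[
0\to\Lambda^{a+i+s}V\otimes\cO_Y(-i-s)\to\ldots\to\Lambda^{a+1}V\otimes\cO_Y(-1)\to\Lambda^a\cM\to0.
\]
Place its $i+s$ terms in degrees $0,\ldots,t$, where $t=i+s-1$, and tensor with $\pi^*M^{-1}$. The resulting complex $P$ is quasi-isomorphic to the shifted vector bundle $\Lambda^a\cM\otimes\pi^*M^{-1}[-t]$. For $m\geq1$ the class $\cO_Y(m)+\pi^*(M-\kappa_jD)$ is ample, as $Y$ embeds in $X\times\bP(V)$. Hence $P\in\cC_Y(\kappa_jD,t)$.

The inequality $i+j<d$ says exactly that $t+j<d+s-1=\dim Y$. By Proposition \ref{bundles: main},
\[
H^j(X,\Lambda^aQ^\vee\otimes M^{-1})=H^{t+j}(Y,P)=0.\qedhere
\]
\end{proof}

\begin{cor}\label{bundles: akn}
If $i+j<d$ and $L-(1+\kappa_j)A_H$ is ample, then $H^j(X,\Omega^i_X\otimes L^{-1})=0$. If $L-\kappa_dA_H$ is ample, then $H^j(X,\Omega^i_X\otimes L)=0$ for all $i+j>d$.
\end{cor}

\begin{proof}
Let $Q=J^1(H)$, so that $\det Q=A_H$. Exterior powers of (\ref{split: jets}) give exact sequences
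\[
H^{j-1}(\Omega_X^{i-1}\otimes L^{-1})\to H^j(\Omega^i_X\otimes L^{-1})\to H^j(\Lambda^iQ\otimes L(iH)^{-1}).
\]
The last group vanishes by Theorem \ref{intro: le potier} with $D=A_H$, and the first vanishes by induction on $j$. This proves the first assertion.

By Serre duality, the second assertion concerns the groups $H^j(\Omega_X^i\otimes L^{-1})$ with $i+j<d$. If $i\geq1$, then $1+\kappa_j=\kappa_{j+2}\leq\kappa_d$, and the first assertion applies. If $i=0$, use Theorem \ref{intro: le potier} with $Q=\cO_X$ and $D=A_H$.
\end{proof}

\section{Quotients of complete intersections by \texorpdfstring{$\alpha_q$}{alpha q}}\label{examples}

In this section we prove Theorem \ref{intro: optimal}. The examples are of Godeaux-Serre type, like the approximations of classifying stacks of infinitesimal groups in \cite{antieau-bhatt-mathew}. We use an action of large degree, so that the canonical class is dominated by the contribution of the group.

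Fix $d\geq1$ and $q=p^e\geq4$, and put $\ell=q-2$. Let $S=k[z_0,\ldots,z_d,y_0,\ldots,y_d]$ with its standard grading. The group scheme $G=\alpha_q=\Spec k[\epsilon]/\epsilon^q$ acts on $S$ by
\[
z_a\mapsto z_a,\qquad y_a\mapsto y_a+\epsilon z_a^{q-1}.
\]
The action is homogeneous if $\epsilon$ has degree $-\ell$. Put
\[
w_{ab}=z_a^{q-1}y_b-z_b^{q-1}y_a,\qquad\theta_a=y_a/z_a^{q-1},\qquad B_a=k[z_0,\ldots,z_d,z_a^{-1}][w_{ab}:b\neq a].
\]
Then $S[z_a^{-1}]=B_a[\theta_a]$, and $G$ fixes $B_a$ and translates $\theta_a$. The spectra of the invariant rings $B_a[\theta_a^q]$ glue to a smooth variety $\widehat W$, over which $\{z\neq0\}\subset\Spec S$ is a $G$-torsor.

The quotient $W=\widehat W/\bG_m$ is covered by affine spaces of dimension $2d+1$, with coordinates $z_b/z_a$, $w_{ab}/z_a^q$ and $y_a^q/z_a^q$. Let $\cO_W(1)$ be the pullback of $\cO(1)$ under $z:W\to\bP^d$. Let $\Sigma\subset H^0(W,\cO_W(q))$ be spanned by the $y_a^q$, the $w_{ab}$, and the monomials of degree $q$ in $z$. The above coordinates show that $\Sigma$ defines a locally closed embedding of $W$.

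Let $X\subset W$ be cut out by $d+1$ general elements $f_0,\ldots,f_d\in\Sigma$, and let $\widehat X\subset\widehat W$ be its preimage. After a linear change of the equations, $f_a\equiv y_a^q$ modulo $(z_0,\ldots,z_d)$. So $R=S/(f_0,\ldots,f_d)$ is a complete intersection of dimension $d+1$, finite over $k[z_0,\ldots,z_d]$. Denote its irrelevant ideal by $\fm$. The map $\Spec R\setminus\{\fm\}\to\widehat X$ is a $G$-torsor. It follows that $X$ is connected and finite over $\bP^d$. By Bertini's theorem, $X$ is a smooth projective variety of dimension $d$, and $H=\cO_X(q)$ is very ample.

We have $B_a[z_b^{-1}]=B_b[z_a^{-1}]$, and this ring contains $\theta_b-\theta_a=w_{ab}/(z_az_b)^{q-1}$. Therefore the differentials of the coordinates $\theta_a^q$ glue to a one-form $\sigma$ on $\widehat W$, of degree $-q\ell$. Likewise, the $B_a$-linear derivations $\partial/\partial(\theta_a^q)$ glue to a vector field $v$ on $\widehat W$.

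\begin{lm}\label{examples: canonical}
We have $\omega_X\simeq\cO_X((q+d)\ell)$.
\end{lm}

\begin{proof}
Let $\nu_a$ be the volume form on $\Spec B_a$ such that $\nu_a\wedge d\theta_a$ is the standard volume form on $\Spec S$. The $\nu_a$ agree on overlaps and have degree $2d+2+\ell$. So the forms $\nu_a\wedge\sigma$ glue to a volume form on $\widehat W$ of degree $2d+2-(q-1)\ell$. Hence $\omega_W\simeq\cO_W((q-1)\ell-2d-2)$. Adjunction adds $(d+1)q$, and $(d+1)q-2d-2=(d+1)\ell$.
\end{proof}

\begin{pr}\label{examples: nonvanishing}
If $i\geq1$, $j\geq0$ and $i+j\leq d$, then
\[
H^j\big(X,\Omega^i_X(i-(1+\kappa_j)q\ell)\big)\neq0.
\]
\end{pr}

\begin{proof}
Representations of $G$ are modules over $k[u_0,\ldots,u_{e-1}]/(u_0^p,\ldots,u_{e-1}^p)$, where $u_m$ is dual to $\epsilon^{p^m}$ and has degree $p^m\ell$. The minimal resolution of $k$ over $k[u_{e-1}]/u_{e-1}^p$ has differentials $u_{e-1}$ and $u_{e-1}^{p-1}$ in alternation, so its $j$-th generator has degree $\kappa_jq\ell$. By the K\"unneth formula, there is a non-zero class $\gamma\in H^j(G,k)$ of degree $-\kappa_jq\ell$.

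A finitely generated graded $R$-module $N$ with a compatible $G$-action descends to a sheaf $\cN$ on $\widehat X$. The terms of the \v{C}ech complex of $N$ for $z_0,\ldots,z_d$ are $G$-acyclic, since the torsor is trivial on each chart. Their invariants compute $H^*(\widehat X,\cN)$. The fiber of the map from $N$ to its \v{C}ech complex computes local cohomology at $\fm$. We thus get natural graded maps
\begin{equation}\label{examples: comparison}
H^j(G,N)\to H^j(\widehat X,\cN),\qquad\text{injective for }j<\depth N.
\end{equation}
In particular, $\gamma$ gives a class in $H^j(X,\cO_X(-\kappa_jq\ell))$. Put
\[
\eta=\sum_{a=0}^{i-1}(-1)^az_a\,dz_0\wedge\ldots\wedge\widehat{dz_a}\wedge\ldots\wedge dz_{i-1}.
\]
Contraction with the Euler vector field kills both $\sigma$ and $\eta$. So $\sigma\wedge\eta$ is a global section of $\Omega^i_X(i-q\ell)$. We will show that its product with $\gamma$ is non-zero.

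Consider the free equivariant $R$-module $\Phi=R\sigma\oplus(R\otimes_S\Omega^1_S)$, with $\sigma$ invariant. For a local function $g$ on $\widehat W$ put $\partial g=v(g)\sigma+d_Sg$, where $d_S$ is the differential on $\Spec S$. This derivation takes values in the invariants of localizations of $\Phi$. It sends the coordinates $z_b,w_{ab},\theta_a^q$ to $dz_b,dw_{ab},\sigma$, which form part of a basis of $\Phi[z_a^{-1}]$. Since $\widehat X$ is smooth, the invariant elements
\[
\partial f_a=z_a^{q(q-1)}\sigma+d_Sf_a\in\fm^{q-1}\Phi\qquad(0\leq a\leq d)
\]
are linearly independent at every point other than $\fm$. Put
\[
N=\Lambda^i\big(\Phi/(\partial f_0,\ldots,\partial f_d)\big).
\]
Then $\partial$ induces a map $\Omega^i_{\widehat X}\to\cN$, which takes $\sigma\wedge\eta$ to the invariant element of $N$ with the same name.

The Koszul complex with terms $\Gamma^m(R^{d+1})\otimes\Lambda^{i-m}\Phi$, where $\Gamma^m$ denotes divided powers, has length $i$ and resolves $N$ away from $\fm$. Since $i\leq\depth R=d+1$, the acyclicity lemma \cite[I.1.8]{peskine-szpiro} shows that it is a free resolution of $N$. Hence $\depth N\geq d+1-i>j$. By (\ref{examples: comparison}), it now suffices to show that the map $k\to N$ given by $\sigma\wedge\eta$ is injective on $H^j(G,-)$.

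Because $q\geq4$, we have $N/\fm^2N=\Lambda^i\Phi/\fm^2\Lambda^i\Phi$. The group $G$ acts trivially on this space, since it moves $y_a$ by a multiple of $z_a^{q-1}$ and $dy_a$ by a multiple of $z_a^{q-2}dz_a$. The image of $\sigma\wedge\eta$ in it is non-zero. So $k\to N$ is a split injection of $G$-modules, which finishes the proof.
\end{proof}

\begin{cor}\label{examples: optimal}
Let $i\geq1$, $j\geq0$, $i+j<d$, $c<1+\kappa_j$, and let $b$ be arbitrary. For $q$ large, the line bundle $L=\cO_X((1+\kappa_j)q\ell-i)$ is ample, $L-cK_X-bH$ is ample, and $H^j(X,\Omega^i_X\otimes L^{-1})\neq0$.
\end{cor}

\begin{proof}
The non-vanishing is Proposition \ref{examples: nonvanishing}. The bundle $\cO_X(1)$ is ample, and by Lemma \ref{examples: canonical} the class $L-cK_X-bH$ is its multiple by
\[
(1+\kappa_j)q\ell-i-c(q+d)\ell-bq=(1+\kappa_j-c)q^2+O(q).
\]
This is positive for large $q$.
\end{proof}

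\begin{rem}
Taking $(i,j)=(1,n-1)$ for $1\leq n<d$, we see that the coefficient in Theorem \ref{intro: splitting}(3) cannot be lower than $\kappa_{n+1}\geq\lceil\frac n2\rceil$. So that bound, which holds for all $A$-splittings, is within $\frac1{p-1}$ of the best one depending only on $n$ and $p$.
\end{rem}

\begin{thebibliography}{ABM21}

\bibitem[ABM21]{antieau-bhatt-mathew} B. Antieau, B. Bhatt, and A. Mathew. Counterexamples to Hochschild-Kostant-Rosenberg in characteristic $p$. {\it Forum Math. Sigma}, 9:e49, 2021.

\bibitem[Ara04]{arapura} D. Arapura. Frobenius amplitude and strong vanishing theorems for vector bundles. With an appendix by D. S. Keeler. {\it Duke Math. J.}, 121:231--267, 2004.

\bibitem[DI87]{deligne-illusie} P. Deligne and L. Illusie. Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham. {\it Invent. Math.}, 89:247--270, 1987.

\bibitem[DF15]{dicerbo-fanelli} G. Di Cerbo and A. Fanelli. Effective Matsusaka's theorem for surfaces in characteristic $p$. {\it Algebra Number Theory}, 9:1453--1475, 2015.

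\bibitem[Fuj83]{fujita} T. Fujita. Vanishing theorems for semipositive line bundles. In {\it Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016, pages 519--528. Springer, 1983.

\bibitem[Gre84]{green} M. Green. Koszul cohomology and the geometry of projective varieties. {\it J. Differential Geom.}, 19:125--171, 1984.

\bibitem[IY26]{ishizuka-yoshikawa} R. Ishizuka and S. Yoshikawa. Hodge-Tate splitting and Akizuki-Nakano vanishing in positive characteristic. arXiv:2609.00567, 2026.

\bibitem[Kat70]{katz} N. Katz. Nilpotent connections and the monodromy theorem: applications of a result of Turrittin. {\it Publ. Math. IH\'ES}, 39:175--232, 1970.

\bibitem[Kaw26]{kawakami} T. Kawakami. Differential forms on $F$-singularities. arXiv:2612.29849, 2026.

\bibitem[KT26]{kawakami-tanaka} T. Kawakami and H. Tanaka. Mumford vanishing for threefolds in positive characteristic. arXiv:2604.13823, 2026.

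\bibitem[Kee08]{keeler} D. S. Keeler. Fujita's conjecture and Frobenius amplitude. {\it Amer. J. Math.}, 130:1327--1336, 2008.

\bibitem[Kol96]{kollar} J. Koll\'ar. {\it Rational curves on algebraic varieties}. Springer, 1996.

\bibitem[LR97]{lauritzen-rao} N. Lauritzen and A. P. Rao. Elementary counterexamples to Kodaira vanishing in prime characteristic. {\it Proc. Indian Acad. Sci. Math. Sci.}, 107:21--25, 1997.

\bibitem[Laz04]{lazarsfeld} R. Lazarsfeld. {\it Positivity in algebraic geometry II}. Springer, 2004.

\bibitem[Ogu04]{ogus} A. Ogus. Higgs cohomology, $p$-curvature, and the Cartier isomorphism. {\it Compos. Math.}, 140:145--164, 2004.

\bibitem[PS73]{peskine-szpiro} C. Peskine and L. Szpiro. Dimension projective finie et cohomologie locale. {\it Publ. Math. IH\'ES}, 42:47--119, 1973.

\bibitem[Pet25]{petrov} A. Petrov. Decomposition of de Rham complex for quasi-$F$-split varieties. arXiv:2502.13356, 2025.

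\bibitem[Ray78]{raynaud} M. Raynaud. Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$. In {\it C. P. Ramanujam, a tribute}, pages 273--278. Springer, 1978.

\bibitem[YZ26]{ye-zhu} F. Ye and Z. Zhu. On vanishing theorems and Bogomolov's inequality on surfaces in positive characteristic. arXiv:2603.06975, 2026.

\end{thebibliography}

\end{document}
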